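# The rational cohomology of $\mathcal A_g$ for $g\le 7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Betti numbers of the moduli space $\mathcal A_g$ of principally polarized abelian varieties, equivalently those of $\mathrm{Sp}_{2g}(\mathbb Z)$, for $g=4,5,6,7$. They were known for $g\le3$. In genus 4 this proves a conjecture of Pal and Payne on the mixed Hodge structure. In genus 5 it proves their conjecture up to extension classes.

The tool is a structure theorem for the automorphic forms with a given cuspidal support. It produces a complex of invariant differential forms, whose cohomology is spanned by tensor products of primitive forms.

**Résumé.** On calcule les nombres de Betti de $\mathcal A_g$ pour $g=4,5,6,7$, à l'aide d'un théorème de structure pour les formes automorphes de support cuspidal donné.

## Introduction

Our purpose is to determine the rational cohomology of $\mathcal A_g$ in every degree, up to genus 7.

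The last case known was $g=3$, due to Hain [H]. Hulek and Tommasi [HT1] suggested the answer for $g=4$, but the vanishing of the odd cohomology remained open. For $g\le7$ one knows the Euler characteristic [HT2] and the top weight part [B+]. Brown, Chan, Galatius and Payne [BCGP] showed that the weight zero part of $\bigoplus_gH_c^*(\mathcal A_g)$ is a Hopf algebra. Pal and Payne [PP] proved that the whole space is a free module over it. They deduced lower bounds for the Betti numbers and conjectured that these are attained in genus 4 and 5.

To state the result we introduce the polynomials
$$n_h=t^{2h}\prod_{0<i<h}(1+t^{2i}),\qquad r_3=t^6,\quad r_5=t^{10}(1+t^5),\quad r_7=t^{14}(1+t^5)(1+t^9).$$
We put $a_h=0$ for $h<0$, and
$$a_h=n_h+r_3a_{h-3}+r_5a_{h-5}+r_7a_{h-7}\qquad(0\le h\le7).$$

**Main Theorem.** *The polynomial $\sum_i\dim H^i_c(\mathcal A_g;\mathbb Q)\,t^i$ is equal to*
$$\begin{array}{ll}
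a_g&\text{for } g\le5,\\
a_6+t^{12}a_4&\text{for } g=6,\\
a_7+t^{13}a_4+(t^{14}+5t^{22}+t^{24}+t^{26})\,a_3&\text{for } g=7.
\end{array}$$

For instance, by Poincaré duality, the Poincaré polynomial of $\mathrm{Sp}_8(\mathbb Z)$ is
$$1+t^2+t^4+2t^6+t^8+t^{10}+2t^{12}.$$
The consequences for the conjectures of [PP] are given in 5.4.

The proof starts from Franke's theorem, which expresses the cohomology through Eisenstein series, with one summand for each cuspidal support. Franke [F1] also constructed a spectral sequence for each summand. The difficulty is to find its differentials. For the summand containing the constant functions he gave a topological model [F2], from which the terms $a_g$ could presumably be extracted as well. That paper is the closest to ours.

From genus 6 on, the discriminant $\Delta$ contributes other summands, and so does the Schottky form in genus 7. We treat all summands by one argument. It determines the kernels of the components of the first differential in all degrees. For nonvanishing of residual classes in the lowest degree, see Rohlfs and Speh [RS].

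**Section 1** recalls what we need about Eisenstein series. **Section 2** contains the structure theorem and the list of cuspidal supports. In **Section 3** we express the first page of the spectral sequence through invariant forms, and in **Section 4** we compute the second page. **Section 5** goes through the supports one by one. The Appendix gives a tableau of the Betti numbers.

Arthur's endoscopic classification [Ar] is used once, in 2.4, and our results are subject to the same hypotheses as that book.

**Notation, convention.** Lie algebras are complexified, and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ is the Cartan decomposition for $G=\mathrm{Sp}_{2n}$ and $K=U(n)$. For a Levi subgroup $M$ we write $\mathfrak m=\mathfrak m^1\oplus\mathfrak a$, where $\mathfrak a$ corresponds to the split centre. Parabolic induction is normalized. The $K$-finite dual of $V$ is denoted $V^\vee$. All automorphic forms have level one.

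## 1. Eisenstein series

We describe the cuspidal data that will occur, and we locate the poles of their Eisenstein series. The general reference is [MW].

**1.1. Blocks and configurations.** A *block* is one of the following.

- The block $[i]$, for $1\le i\le7$, is the trivial character of $\mathrm{GL}_1$ with the exponent $x=i$. Its label is $i$.
- The block $[a,b]$, for $(a,b)=(6,5)$ or $(7,4)$, is the unitary cuspidal representation of $\mathrm{GL}_2$ attached to $\Delta$, with the exponent $y=(a-b)/2$. Its twist by $|\det|^y$ has infinitesimal character $(a,-b)$. Its labels are $a,b$.
- The blocks $F^\pm$ are the cuspidal representations of $\mathrm{Sp}_8$ generated by the Schottky form of weight 8 and by its conjugate. Their labels are $7,6,5,4$.

A *configuration* $\varphi$ is a set of blocks with disjoint labels. If it has $n$ labels, it defines a Levi subgroup $M$ of $\mathrm{Sp}_{2n}$, a unitary cuspidal representation $\pi$ of $M$ with $\pi_\infty$ tempered, and a point $s_0\in\mathfrak a^*$ whose coordinates are the exponents.

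Up to scalars, the roots of $\mathfrak a$ give the linear forms $x\pm x'$, $x\pm y$, $y\pm y'$, $x$, $y$ on $\mathfrak a^*$. None of them vanishes at $s_0$. We call a root *positive* if it is positive at $s_0$.

A *link* is a root $x-x'$, $y-y'$ or $x$ with value 1 at $s_0$, or a root $y$ with value $1/2$. The links are linearly independent. We denote their set by $\Sigma$, and we put $z_\alpha(s)=\alpha(s-s_0)$ for $\alpha\in\Sigma$.

A root is *neutral* if it has the form $\pm x\pm y$, for blocks $[i]$ and $[a,b]$ with $i<b$.

**1.2. Intertwining operators.** A chamber $o$ of the root arrangement defines a parabolic subgroup $P_o$ with Levi subgroup $M$. The induced forms of level one make up the module $I_o(s)=\mathrm{Ind}_{P_o}^G(\pi_\infty\otimes e^s)$. The global intertwining operators $M_{o'|o}(s):I_o(s)\to I_{o'}(s)$ are meromorphic, and $M_{o''|o}=M_{o''|o'}M_{o'|o}$.

**1.3. Lemma.** *Let $o,o'$ be adjacent chambers, separated by a positive root $\beta$ which is positive on $o$. Then $M_{o'|o}=c_\beta A_\beta$, where the archimedean operator $A_\beta$ is holomorphic at $s_0$ and $c_\beta$ is a scalar function. If $\beta$ is a link, then $z_\beta c_\beta$ is holomorphic and nonzero at $s_0$. Otherwise the same holds for $c_\beta$. If $\beta$ is neutral, then $A_\beta(s_0)$ is invertible.*

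*Proof.* Since $\pi_\infty$ is tempered and $\beta(s_0)>0$, the integral defining $A_\beta$ converges near $s_0$ and is not zero. By the Gindikin–Karpelevich formula [L], the factor $c_\beta$ is the following function of $u=\beta(s)$. The $L$-functions are centred at $1/2$ and have no gamma factors.

| $\beta$ | $c_\beta$ |
|---|---|
| $x\pm x'$, or $x$ without $F^\pm$ | $\zeta(u)/\zeta(u+1)$ |
| $\pm x\pm y$ | $L(u,\Delta)/L(u+1,\Delta)$ |
| $y\pm y'$ | $L(u,\Delta\times\Delta)/L(u+1,\Delta\times\Delta)$ |
| $y$ | $L(u,\Delta)\zeta(2u)/\big(L(u+1,\Delta)\zeta(2u+1)\big)$ |
| $x$ with $F^\pm$ | $\zeta(u)L(u-\frac32,\Delta)/\big(\zeta(u+1)L(u+\frac52,\Delta)\big)$ |

The last line uses the fact that the Schottky form is the Ikeda lift of $\Delta$ [I]. At $s_0$, every argument lies in the range of absolute convergence, with three exceptions:

- the simple poles at 1, which occur exactly for the links;
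- the value $L(\frac12,\Delta)$, which is nonzero because $\Delta$ is positive on the imaginary axis;
- the value $L(-\frac12,\Delta)$, which is nonzero by the functional equation.

If $\beta$ is neutral, then $A_\beta(s_0)$ is induced from an operator on a standard module of $\mathrm{GL}_3(\mathbb R)$. This module is built from a discrete series with parameter $(a,-b)$ and a character with parameter $\pm i$, where $a>\pm i>-b$. Translation to the infinitesimal character $(1,0,-1)$ turns it into a unitarily induced module, which is irreducible. Hence it is irreducible, and $A_\beta(s_0)$ is invertible. ∎

**1.4. The module $\mathcal F_\varphi$.** Let $\mathrm{Inv}(o)$ be the set of positive roots that are not neutral and are negative on $o$. Suppose $\mathrm{Inv}(o)\subset\mathrm{Inv}(o')$. Applying 1.3 along a minimal gallery, we see that
$$N_{o'|o}:=\Big(\prod_{\alpha\in\Sigma\cap(\mathrm{Inv}(o')\setminus\mathrm{Inv}(o))}z_\alpha\Big)M_{o'|o}$$
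is holomorphic at $s_0$. These operators compose transitively. They are invertible when the two inversion sets coincide.

Let $o_0$ be the chamber of $s_0$, and let $E(f,s)$ be the Eisenstein series attached to $I_{o_0}$. Its cuspidal constant terms are sums of Weyl translates of the $M_{o|o_0}(s)f$. They control its singularities [MW, IV.1.9], so $\prod_{\alpha\in\Sigma}z_\alpha\cdot E(f,s)$ is holomorphic at $s_0$. Let $\mathcal F_\varphi$ be the span of its Taylor coefficients.

Let $S$ be the space of distributions on $\mathfrak a^*$ supported at $s_0$. It is a module over the germs of holomorphic functions. The family $I_o(s)$ makes $I_o\otimes S$ a $(\mathfrak g,K)$-module, and taking Taylor coefficients is a surjection $\widetilde E:I_{o_0}\otimes S\to\mathcal F_\varphi$.

Let $\gamma_o:\mathcal F_\varphi\to I_o\otimes S$ be the part of the constant term along $P_o$ with exponent $s_0$. Since $s_0$ is regular, we have
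$$\gamma_o\widetilde E=\Big(\prod_{\alpha\in\Sigma\setminus\mathrm{Inv}(o)}z_\alpha\Big)N_{o|o_0}.\tag{1}$$
An element of $\mathcal F_\varphi$ killed by all the $\gamma_o$ is zero [MW, I.3.4].

**1.5. Franke's theorem.** By [F1, Theorem 18] and [FS, Theorem 1.4],
$$H^*(\mathrm{Sp}_{2g}(\mathbb Z);\mathbb C)\cong\bigoplus H^*(\mathfrak g,K;\mathcal F_{M,\pi,s_0}).$$
The sum is over the conjugacy classes of triples $(M,\pi,s_0)$ with $\pi$ cuspidal of level one, such that $\pi_\infty\otimes e^{s_0}$ induces the infinitesimal character $(g,\dots,1)$. The module $\mathcal F_{M,\pi,s_0}$ is spanned by Taylor coefficients as in 1.4, starting from all the $\pi$-isotypic cusp forms.

We put $H_\varphi^*=H^*(\mathfrak g,K;\mathcal F_\varphi^\vee)$. By Poincaré duality, this is the contribution of $\varphi$ to $H_c^*(\mathcal A_g;\mathbb C)$.

## 2. The structure theorem

We show that $\mathcal F_\varphi$ is assembled from induced modules indexed by the subsets of $\Sigma$. These are the graded pieces of Franke's filtration [F1, Theorem 14]. We construct the filtration directly, because we need to know the extensions.

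**2.1. Segments.** For $J\subset\Sigma$, let $M_J\supset M$ be the Levi subgroup whose roots are those in the span of $J$. It has one symplectic factor, possibly trivial, and some general linear factors, which we call *segments*. An *$x$-segment* is a chain of blocks $[i]$ joined by links of $J$. A *$y$-segment* is such a chain of blocks $[a,b]$. Every positive root of $M_J$ that is not neutral is a nonnegative combination of $J$.

A parabolic subgroup $P_J=M_JN_J$ is *admissible* if every other positive root that is not neutral occurs in $N_J$. We obtain one by listing the segments in decreasing order of mean exponent. If $P_{J\cup\alpha}$ is admissible, then so is the parabolic subgroup of it that has Levi subgroup $M_J$ and has $\alpha$ in its radical.

Let $\sigma_J$ be the irreducible $M_J(\mathbb R)$-module with Langlands data $(\pi_\infty,s_0)$. Let $S_J\subset S$ be the subspace killed by the $z_\alpha$ for $\alpha\in J$. It consists of distributions on $s_0+\mathfrak a_J^*$. For $P_J$ admissible, the family $\mathrm{Ind}_{P_J}^G(\sigma_J\otimes e^{s-s_0})$ defines a module
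$$\mathcal G_J=\mathrm{Ind}_{P_J}^G(\sigma_J)\otimes S_J .$$
We write $\mathcal G_J[z_\alpha]$ for the kernel of $z_\alpha$.

**2.2. Theorem (Structure Theorem).** *Let $\varphi$ be a configuration.*

*(a) The module $\mathcal F_\varphi$ has a finite decreasing filtration with $\mathrm{gr}^p\cong\bigoplus_{|J|=p}\mathcal G_J$.*

*(b) In the associated spectral sequence, the component $H^i(\mathcal G_J)\to H^{i+1}(\mathcal G_{J'})$ of $d_1$ is zero unless $J'=J\cup\alpha$. In that case it is the connecting map of*
$$0\to\mathcal G_J[z_\alpha]\to\mathcal G_J\xrightarrow{z_\alpha}\mathcal G_J\to0,$$
*followed by the map induced by a surjection $\nu:\mathcal G_J[z_\alpha]\to\mathcal G_{J'}$.*

*(c) If $P_J\subset P_{J'}$, then $\nu$ is induced from a surjection $\mathrm{Ind}^{M_{J'}}\sigma_J\to\sigma_{J'}$.*

*The filtration and its summands do not depend on the $P_J$. Only their identification with the $\mathcal G_J$ does.*

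*Proof.* Let $o_J^+$ and $o_J$ be the chambers contained in $P_J$ for which $s_0$ is dominant, respectively antidominant, inside $M_J$. Then $\mathrm{Inv}(o_J^+)$ is empty, and $\mathrm{Inv}(o_J)$ consists of the positive roots of $M_J$ that are not neutral. In particular $\Sigma\cap\mathrm{Inv}(o_J)=J$, and $J\subset\mathrm{Inv}(o)$ implies $\mathrm{Inv}(o_J)\subset\mathrm{Inv}(o)$.

The operator $N_{o_J^+|o_0}$ is invertible. By 1.3, on $s_0+\mathfrak a_J^*$ the operator $N_{o_J|o_J^+}$ is induced from a nonzero multiple of the long intertwining operator of $M_J(\mathbb R)$, whose image is $\sigma_J$. Hence $N_{o_J|o_0}$ maps $I_{o_0}\otimes S_J$ onto $\mathcal G_J$.

Put $\mathcal F_J=\widetilde E(I_{o_0}\otimes S_J)$. By (1), the map $\gamma_o\widetilde E$ vanishes on $I_{o_0}\otimes S_J$ unless $J\subset\mathrm{Inv}(o)$. In that case it factors through $N_{o_J|o_0}$. Therefore $\widetilde E$ induces a surjection $e_J:\mathcal G_J\to\mathcal F_J$, and
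$$\gamma_{o_J}e_J=z,\qquad\text{where } z:=\prod_{\alpha\in\Sigma\setminus J}z_\alpha .$$
The $z_\alpha$ are independent coordinates. So $z$ is surjective on $\mathcal G_J$, with kernel $\sum_{\alpha\notin J}\mathcal G_J[z_\alpha]$. Moreover $e_J(\mathcal G_J[z_\alpha])=\mathcal F_{J\cup\alpha}$. It follows that $\gamma_{o_J}$ gives an isomorphism
$$\mathcal F_J\Big/\sum_{\alpha\notin J}\mathcal F_{J\cup\alpha}\cong\mathcal G_J .$$
Since $\gamma_{o_J}$ kills $\mathcal F_{J'}$ unless $J'\subset J$, the filtration $F^p=\sum_{|J|\ge p}\mathcal F_J$ satisfies (a).

Let $|J|=p$. The map $e_J$ sends the exact sequence
$$0\to\ker z\to\mathcal G_J\xrightarrow{z}\mathcal G_J\to0$$
to $0\to F^{p+1}\to F^p\to\mathrm{gr}^p\to0$. For $|J'|=p+1$, formula (1) shows that $\gamma_{o_{J'}}e_J=0$ unless $J'=J\cup\alpha$. In that case its restriction to $\ker z$ is $\nu\circ(z/z_\alpha)$, where $\nu=N_{o_{J'}|o_J}$. Multiplication by $z/z_\alpha$ maps the sequence above to the sequence in (b), and it is the identity on the quotients. This proves (b).

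If $P_J\subset P_{J'}$, then $o_J$ and $o_{J'}$ are separated only by roots of $M_{J'}$. This gives (c). ∎

**2.3. Corollary.** *If $\Sigma$ is a basis of $\mathfrak a\ne0$, then $\mathcal F_\Sigma\cong\sigma_\Sigma$ consists of square-integrable forms and is not cuspidal.*

*Proof.* The map $\gamma_{o_\Sigma}$ is nonzero on $\mathcal F_\Sigma$, and $\gamma_o$ vanishes on it unless all links are negative on $o$. The point $s_0$ is a combination of the links with strictly positive coefficients. So Langlands' criterion [MW, I.4.11] applies. ∎

**2.4. Proposition.** *For $g\le7$, the triples of 1.5 are the configurations with labels $1,\dots,g$. In each of them $\pi$ has cuspidal multiplicity one.*

*Proof.* Chenevier and Lannes [CL, Theorem F] classified the algebraic cuspidal representations of $\mathrm{PGL}_m$ of level one and motivic weight at most 22. Those of motivic weight at most 14 are $1$ and $\Delta$. A general linear factor of $\pi\otimes e^{s_0}$ has an integral infinitesimal character with entries in $[-7,7]$. By Clozel's purity lemma it is a twist of such a representation. So it is conjugate to a block $[i]$, or to a block $[a,b]$ with $a+b=11$.

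Now consider the discrete spectrum of $\mathrm{Sp}_{2n}$ in level one, for a regular integral infinitesimal character with entries at most 7. By the same classification, its Arthur parameters are
$$\psi=\Delta[d]\oplus[2h+1],\qquad d\in\{0,2,4\}.$$
Here $h\le4$ if $d=2$, and $h\le3$ if $d=4$. The parameter with $d=0$ gives the trivial representation.

For $d>0$, the archimedean packet is the Adams–Johnson packet [AJ, AMR]. It has one member $A_{\mathfrak q}(\lambda)$ for each Levi subgroup $U(p,q)\times\mathrm{Sp}_{2h}(\mathbb R)$ with $p+q=d$. The Langlands data of this member contain $\min(p,q)$ factors $\mathrm{GL}_2$ [VZ, Theorem 6.16].

The component group of $\psi$ has order two and is generated by $s_\psi$. The character attached to $(p,q)$ takes the value $(-1)^{pq}=(-1)^p$ on $s_\psi$, up to a sign independent of $p$. By the multiplicity formula ([Ar, Theorem 1.5.2]; see [T, §4] for level one), the members with $p$ of one parity occur once. The others do not occur.

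Apply 2.3 to $[h],\dots,[1]$ together with $[6,5]$ if $d=2$, and together with $[7,4],[6,5]$ if $d=4$. We obtain a noncuspidal discrete representation with parameter $\psi$ and $p=d/2$. For $d=2$ this accounts for everything. For $d=4$ there remain $p=0$ and $p=4$. When $h=0$ these are $F^\pm$. When $h>0$ they are the noncuspidal representations obtained by applying 2.3 to $[h],\dots,[1],F^\pm$. ∎

The supports are therefore the following.

| name | genus | blocks |
|---|---|---|
| $T_g$ | $g\le7$ | $[g],\dots,[1]$ |
| $D$ | 6 | $[6,5],[4],[3],[2],[1]$ |
| $DD$ | 7 | $[7,4],[6,5],[3],[2],[1]$ |
| $F^\pm$ | 7 | $F^\pm,[3],[2],[1]$ |
| $D'$ | 7 | $[7],[6,5],[4],[3],[2],[1]$ |
| $D''$ | 7 | $[6],[5],[7,4],[3],[2],[1]$ |

## 3. Invariant forms

In this section and the next, $\varphi$ is one of $T_g$, $D$, $DD$, $F^\pm$. It has $h$ blocks $[i]$ and $k$ blocks $[a,b]$. We dualize the spectral sequence of 2.2, so that it converges to $H_\varphi^*$, and we identify its first page.

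**3.1. The group $L$.** We define an element $H\in\mathfrak k\cap\mathfrak m$, with eigenvalues $0,\pm1$ on $\mathbb C^{2g}$, block by block. It is zero on each block $[i]$. On a block $[a,b]$ it generates $\mathfrak{so}_2$. On $F^\pm$ it generates the centre of $\mathfrak u(4)$, with the sign that makes its eigenvalues on $\pi_\infty^\vee$ positive.

Let $\mathfrak q=\mathfrak l\oplus\mathfrak u$ be the sum of the zero and the positive eigenspaces of $H$ in $\mathfrak g$. Let $L$ be the centralizer of $H$. Put $R=\dim(\mathfrak u\cap\mathfrak p)$, and let $c$ be the eigenvalue of $H$ on the line $v=\Lambda^R(\mathfrak u\cap\mathfrak p)$.

| $\varphi$ | $L$ | $R$ | weight of $v$ | $c$ |
|---|---|---|---|---|
| $T_g$ | $\mathrm{Sp}_{2g}(\mathbb R)$ | 0 | 0 | 0 |
| $D$ | $U(1,1)\times\mathrm{Sp}_8(\mathbb R)$ | 10 | $(6,0,0,0,0,-6)$ | 12 |
| $DD$ | $U(2,2)\times\mathrm{Sp}_6(\mathbb R)$ | 18 | $(6,6,0,0,0,-6,-6)$ | 24 |
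| $F^\pm$ | $U(4)\times\mathrm{Sp}_6(\mathbb R)$ | 22 | $(8,8,8,8,4,4,4)$, up to sign | 32 |

In all cases $O(h)$ acts trivially on $v$.

Put $K_J=K\cap M_J$ and $\mathfrak p_J=\mathfrak p\cap\mathfrak m_J^1$. The graded space of *invariant forms* attached to $J$ is
$$C_J=\mathrm{Hom}_{L\cap K_J}\big(\Lambda(\mathfrak l\cap\mathfrak p_J),\mathbb C\big).$$
There is a restriction map $C_{J\cup\alpha}\to C_J$.

Fix an admissible $P_J$, and put $W_J=\sigma_J^\vee\otimes e^{\rho_{P_J}}$. Let $E_J\subset\Lambda\mathfrak n_J$ be the $M_J$-module generated by $\Lambda^{\rm top}(\mathfrak u\cap\mathfrak n_J)$. The projection $\mathfrak p_J\oplus\mathfrak a_J\oplus\mathfrak n_J\to\mathfrak p$ is a $K_J$-equivariant isomorphism. It therefore identifies $v$ with the line
$$v_J=\Lambda^{\rm top}(\mathfrak u\cap\mathfrak p_J)\otimes\Lambda^{\rm top}(\mathfrak u\cap\mathfrak n_J).$$

**3.2. Lemma.**

*(a) The module $E_J$ consists of cycles. It is the only constituent of $H_*(\mathfrak n_J)$ with the infinitesimal character of $W_J$.*

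*(b) On every $K_J$-type of $W_J$, the largest eigenvalue of $H$ is at least $c$. Equality holds for a single type $\tau_J$, which has multiplicity one. Its $c$-eigenspace is a line isomorphic to $v$.*

*(c) The complex $\mathrm{Hom}_{K_J}(\Lambda\mathfrak p_J\otimes E_J,W_J)$ has zero differential. Evaluation on $\Lambda(\mathfrak l\cap\mathfrak p_J)\wedge v_J$ identifies it with $C_J$.*

*Proof.* Choose a Cartan subalgebra of $\mathfrak m$ that contains $H$ and is compact modulo $\mathfrak a$. Let $\Lambda$ be the parameter of $\pi_\infty^\vee\otimes e^{-s_0}$, chosen positive on the roots of $\mathfrak u\cap\mathfrak m$.

On the weights of $\mathbb C^{2g}$ with $H=1$, the parameter $\Lambda$ takes the values $g,\dots,h+1$. On those with $H=0$ it takes the values $\pm h,\dots,\pm1$. So the Borel subalgebra $\mathfrak b$ with $\rho_{\mathfrak b}=\Lambda$ lies in $\mathfrak q$.

A root of $\mathfrak l$ that is nonzero on $\mathfrak a$ is not neutral, and its signs on $\Lambda$ and on $s_0$ are opposite. By admissibility, $\mathfrak b\cap\mathfrak n_J=\mathfrak u\cap\mathfrak n_J$. By Kostant's theorem [BW, III.3.1], the line $\Lambda^{\rm top}(\mathfrak b\cap\mathfrak n_J)$ generates the unique constituent with infinitesimal character $\rho_{\mathfrak b}+\rho_{P_J}$. This proves (a).

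Let $A$ be the Vogan–Zuckerman module of $M_J(\mathbb R)$ attached to $\mathfrak q\cap\mathfrak m_J$ and $E_J$. On a $y$-segment it is induced from the identity component. On an $x$-segment it is a character trivial on the orthogonal group. By [VZ, Theorems 5.3 and 5.5], the module $A$ has properties (b) and (c). By [VZ, Theorem 6.16], it has the same Langlands data as $W_J$, except possibly for sign characters on the blocks $[i]$.

To see that these signs are trivial, embed $A$ in the module induced from these data. By Frobenius reciprocity, $\tau_J$ maps nontrivially to the inducing representation. On every type of the latter, the largest eigenvalue of $H$ is at least $c$, because $\Delta$ has weight 12 and the Schottky form has weight 8. Hence the $c$-eigenline of $\tau_J$ has nonzero image. Since $O(h)$ acts trivially on $v$, the signs are trivial, and $A\cong W_J$. ∎

**3.3. Proposition.** *Let $r$ be the number of segments of $M_J$. Then*
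$$H^{R+r+i}(\mathfrak g,K;\mathcal G_J^\vee)\cong C_J^i .$$
*The component $C_{J\cup\alpha}\to C_J$ of $d_1$ has the same kernel as the restriction map.*

*Proof.* The dual of $S_J$ is a power series ring $\mathcal O_J$ in $r=\dim\mathfrak a_J$ variables, on which $\mathfrak a_J$ acts by multiplication. Let $Y$ be $\mathcal O_J$ or $\mathcal O_J/z_\alpha$. Given a cochain with values in $\mathrm{Ind}(\sigma_J^\vee\otimes Y)$, evaluate it at the identity of $G$ and restrict it to $\Lambda(\mathfrak p_J\oplus\mathfrak a_J)\otimes E_J$. By Shapiro's lemma and 3.2(a), as in [BW, III.3.3], this is a quasi-isomorphism onto
$$\mathrm{Hom}_{K_J}(\Lambda\mathfrak p_J\otimes E_J,W_J)\otimes C^*(\mathfrak a_J;Y).$$
The cohomology of $C^*(\mathfrak a_J;\mathcal O_J)$ is a line in degree $r$. Together with 3.2(c), this proves the first assertion.

Put $J'=J\cup\alpha$. Changing $P_J$ changes only the identification of the target, and so does not change the kernel. We may therefore assume $P_J\subset P_{J'}$.

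The cohomology of $C^*(\mathfrak a_J;\mathcal O_J/z_\alpha)$ is a line in each of the degrees $r-1$ and $r$. The connecting map for $z_\alpha$ is an isomorphism on the first line and zero on the second. By 2.2(c), the dual of $\nu$ is induced from an embedding $\sigma_{J'}^\vee\to\mathrm{Ind}^{M_{J'}}\sigma_J^\vee$. Let $\Phi:W_{J'}\to W_J$ be this embedding followed by evaluation at the identity.

By 2.2(b), our component is then a nonzero multiple of
$$\omega\longmapsto\Phi\circ\omega|_{\Lambda\mathfrak p_J\otimes E_J}.$$
Here $E_J\subset\Lambda(\mathfrak n_J\cap\mathfrak m_{J'})\otimes E_{J'}$, and $\mathfrak n_J\cap\mathfrak m_{J'}$ is projected to $\mathfrak p_{J'}$. This projection carries $v_J$ onto $v_{J'}$.

Let $w$ span the $c$-eigenline of $\tau_{J'}$. The map $\Phi$ is $K_J$-equivariant, and it is nonzero on $\tau_{J'}$ by Frobenius reciprocity. By 3.2(b) for $J$, the element $H$ has an eigenvalue at least $c$ on $\Phi(\tau_{J'})$. By 3.2(b) for $J'$, this forces $\Phi(w)\ne0$.

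Suppose that $\omega$ corresponds to $\eta\in C_{J'}$. For $\xi\in\Lambda(\mathfrak l\cap\mathfrak p_J)$, and with compatible generators of the lines $v_J$ and $v_{J'}$, we obtain
$$\Phi\big(\omega(\xi\wedge v_J)\big)=\eta(\xi)\,\Phi(w).$$
So the component is a nonzero multiple of the restriction map. ∎

## 4. Primitive forms

We now compute the cohomology of $d_1$. Only the kernels of its components are needed.

**4.1. The factors of $C_J$.** The group $L\cap M_J$ has a factor $\mathrm{GL}_m(\mathbb R)$ for each $x$-segment of $m$ blocks, and a factor $\mathrm{GL}_m(\mathbb C)$ for each $y$-segment of $m$ blocks. Its remaining noncompact factors are $\mathrm{Sp}_{2h'}(\mathbb R)$ and $U(k',k')$. Hence $C_J$ is a tensor product of the following classical algebras.

- For $\mathrm{GL}_m(\mathbb R)$ we get the exterior algebra $X_m$ on the forms $\omega_{4i+1}=\mathrm{tr}(\theta^{4i+1})$, where $\theta$ is the tautological symmetric matrix of 1-forms and $3\le2i+1\le m$. The Euler form does not occur, since it is not $O(m)$-invariant.
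- For $\mathrm{Sp}_{2m}(\mathbb R)$ we get the cohomology $B_m$ of the Lagrangian Grassmannian. It is generated by the Chern forms $\lambda_1,\dots,\lambda_m$.
- For $\mathrm{GL}_m(\mathbb C)$ and $U(m,m)$, with $m\le2$, we get $X'_m=H^*(SU(m))$ and $B'_m=H^*(\mathrm{Gr}(m,2m))$.

Removing a link from $J$ cuts one factor in two. The restriction is then a map $X_{a+b}\to X_a\otimes X_b$ or $B_{a+b}\to X_a\otimes B_b$, or the analogue for $X',B'$. Both families have the following properties.

**(H1)** *The restrictions $X_m\to X_1\otimes X_{m-1}$ and $B_m\to X_1\otimes B_{m-1}$ are surjective.*

**(H2)** *Their kernels are killed by all the restrictions.*

We call these kernels the *primitive parts*, with the conventions $\mathrm{Prim}\,X_1=0$ and $\mathrm{Prim}\,B_0=\mathbb C$.

Indeed, (H1) holds because generators restrict to generators. The space $\mathrm{Prim}\,X_m$ is zero for $m$ even. For odd $m\ge3$ it is the ideal generated by $\omega_{2m-1}$; these are the forms of compact type used in [BCGP]. For $m\ge1$, the space $\mathrm{Prim}\,B_m$ is the ideal generated by $\lambda_m$. Both generators vanish on every proper Levi subgroup, which gives (H2). For $X',B'$, property (H2) holds for degree reasons.

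The Poincaré polynomials of the nonzero primitive parts that we need are:

| $X_m$, $m=3,5,7$ | $B_m$ | $X'_2$ | $B'_0$ | $B'_1$ | $B'_2$ |
|---|---|---|---|---|---|
| $r_m/t$ | $n_m$ | $t^3$ | $1$ | $t^2$ | $2t^4+t^6+t^8$ |

**4.2. Proposition.** *Let $Z_J\subset C_J$ be the tensor product of the primitive parts of all the factors. Then $d_1$ vanishes on $Z=\bigoplus_JZ_J$, and $E_2\cong Z$.*

*Proof.* The first assertion follows from 3.3 and (H2).

For the second, we prove a more general statement by induction on $h+k$. Let $Y$ be a finite-dimensional space. Consider any differential on $\bigoplus_JC_J\otimes Y$ whose components remove one link and have the same kernels as the restrictions. We claim that the inclusion of $Z\otimes Y$ is a quasi-isomorphism. This is clear if $h=k=0$.

Suppose $h>0$; otherwise we argue in the same way with the $y$-blocks. Number the links of the $x$-blocks $1,\dots,h$, starting from the largest exponent. Filter the complex by the least number $m\ge2$ of a link missing from $J$, with $m=\infty$ if there is none. The differential does not increase $m$.

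Each graded piece is the mapping cone of the chain map that removes link 1. This map has the same kernel as the restriction, so it is surjective by (H1) and a count of dimensions. The graded piece is therefore quasi-isomorphic to the kernel.

For $m$ finite, the kernel is a complex of the same kind, with $h-m$ in place of $h$ and $\mathrm{Prim}\,X_m\otimes Y$ in place of $Y$. For $m=\infty$, it is one with $0$ in place of $h$ and $\mathrm{Prim}\,B_h\otimes Y$ in place of $Y$. By induction, the inclusion of $Z\otimes Y$ is a quasi-isomorphism on every graded piece. ∎

## 5. The computation

By 1.5 and 2.4, the Main Theorem is the sum of the contributions found in 5.1–5.3.

**5.1. The supports $T_g$.** By 3.3 each segment raises the degree by one. So 4.2 shows that $E_2$ has Poincaré polynomial $a_g$. A differential $d_j$ raises the number of segments by $j$.

A segment that contributes to $Z$ has at least three blocks. For $g\le7$, the only terms with two or more segments are therefore $r_3^2n_0$ and $r_3^2n_1$. They have even degree, and so have the terms $n_g$ without segments. Hence $E_2=E_\infty$, and the contribution is $a_g$.

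**5.2. The supports $D$, $DD$ and $F^\pm$.** By 3.3 and 4.2, the Poincaré polynomials of $E_2$ are respectively
$$t^{10}\cdot t^2a_4,\qquad t^{18}(3t^4+t^6+t^8)\,a_3,\qquad t^{22}a_3 .$$
Since $a_3$ and $a_4$ are even, the spectral sequences degenerate at $E_2$.

**5.3. The supports $D'$ and $D''$.** In both cases we choose all the $P_J$ inside one parabolic subgroup $P$. We then apply Shapiro's lemma and Kostant's theorem to $P$ first.

For $D'$, let $P$ have Levi subgroup $\mathrm{GL}_1\times\mathrm{Sp}_{12}$, with $[7]$ on the first factor. The links are those of $D$. The relevant constituent of $H_*(\mathfrak n_P)$ is $H_0$, and the extra segment raises the degree by one. By 2.2, the complex $E_1$ is that of $D$ shifted by one. So $E_2$ lies in odd degrees, and the contribution is $t^{13}a_4$.

For $D''$, let $P$ have Levi subgroup $\mathrm{GL}_2\times\mathrm{GL}_2\times\mathrm{Sp}_6$, with $[6],[5]$ on the first factor and $[7,4]$ on the second. This choice allows admissible $P_J$, because the roots between $[7,4]$ and $[3],[2],[1]$ are neutral. The links are those of $T_3$, together with the link $\alpha$ between $[6]$ and $[5]$.

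The dual parameter is $(-5,-6;4,-7;3,2,1)$. The roots of $\mathfrak n_P$ that are positive on it are
$$e_1-e_4,\quad e_2-e_4,\quad 2e_3,\quad e_3\pm e_j\ \ (j=5,6,7).$$
So the relevant constituent lies in $H_9(\mathfrak n_P)$, and its highest weight is $(1,1;8,-2;0,0,0)$.

The first $\mathrm{GL}_2$ acts on this constituent through the determinant. If $\alpha\notin J$, then $O(1)$ acts by the sign character, and $\mathcal G_J^\vee$ has no cohomology. If $\alpha\in J$, this factor contributes the area form, in degree 2. The second $\mathrm{GL}_2$ contributes a line in degree 1, and the two segments raise the degree by 2.

Hence $E_1$ is the complex of $T_3$ shifted by $9+2+1+2=14$. So $E_2$ lies in even degrees, and the contribution is $t^{14}a_3$.

This completes the proof of the Main Theorem. ∎

**5.4. Corollary (Hodge structures).**

*(a) Conjecture 1.8 of [PP] holds. That is, $H_c^8(\mathcal A_4)$ is an extension of $\mathbb Q(-4)$ by $\mathbb Q(-1)$ given by a nonzero rational multiple of $\zeta(3)$, and every other nonzero $H^i_c(\mathcal A_4)$ is a sum of copies of $\mathbb Q(-i/2)$.*

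*(b) Conjecture 1.9 of [PP] holds after passing to the weight-graded pieces. For $\mathcal A_5$,*
$$\mathrm{Gr}^WH_c^{10}=\mathbb Q\oplus\mathbb Q(-2)\oplus\mathbb Q(-5),\qquad \mathrm{Gr}^WH_c^{12}=\mathbb Q(-3)\oplus\mathbb Q(-6),\qquad H_c^{15}=\mathbb Q,$$
*and every other nonzero $H^i_c$ is a sum of copies of $\mathbb Q(-i/2)$.*

*Proof.* Pal and Payne show that the statement in (a) is equivalent to the vanishing of the odd cohomology of $\mathcal A_4$. This vanishing is part of the Main Theorem.

For (b) we use their inequality [PP, Proposition 1.6]:
$$\dim\mathrm{Gr}^W_wH_c^i(\mathcal A_g)\ \ge\ \sum_m\dim W_0H_c^{i-w}(\mathcal A_m)\cdot\dim\mathrm{Gr}^W_wH_c^w(\mathcal A_{g-m}).$$
The weight zero parts in genus 0, 3 and 5 have Poincaré polynomials $1$, $r_3$ and $r_5$ [H, B+].

By 5.1, the terms without segments survive in the spectral sequence of $T_m$. Dually, the Chern classes of the Hodge bundle generate a subring of $H^*(\mathcal A_m)$ of the corresponding dimensions. It gives a pure Tate quotient of $H^*_c(\mathcal A_m)$ with Poincaré polynomial $n_m$.

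In genus 5 the resulting lower bounds add up to $n_5+r_3n_2+r_5=a_5$, so they are all equalities. The graded pieces not dual to Chern classes have dimension one, and hence are of Tate type. ∎

We do not determine the extension classes in genus 5, nor the weights in genus 6 and 7.

## Appendix. Tableau of Betti numbers

Here $b_i=\dim H^i(\mathrm{Sp}_{2g}(\mathbb Z);\mathbb Q)=\dim H_c^{g(g+1)-i}(\mathcal A_g;\mathbb Q)$. The numbers not listed are zero.

| $g$ | $b_0,b_2,\dots,b_{g^2-g}$ | odd degrees | $\chi$ |
|---|---|---|---|
| 4 | 1, 1, 1, 2, 1, 1, 2 | none | 9 |
| 5 | 1, 1, 1, 2, 2, 2, 2, 2, 1, 2, 3 | $b_{15}=1$ | 18 |
| 6 | 1, 1, 1, 2, 2, 4, 4, 4, 5, 4, 4, 4, 3, 2, 2, 4 | $b_{25}=1$ | 46 |
| 7 | 1, 1, 1, 2, 2, 3, 4, 4, 4, 6, 7, 12, 13, 11, 15, 6, 5, 4, 6, 2, 3, 5 | $b_{23},b_{25},\dots,b_{37}=1,1,1,2,1,2,3,2$ | 104 |

The last column agrees with the Euler characteristics obtained by Taïbi from the trace formula (appendix to [HT2]). These values were not used in the proof.
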